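\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}

\title{Every Bernoulli shift over a non-amenable group factors continuously onto $[0,1]^{G}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every countable non-amenable group $G$ and every $0<p<1$ there is a continuous equivariant map $\{0,1\}^{G}\rightarrow[0,1]^{G}$ which takes independent $p$-coins to independent uniform variables. It follows that all non-trivial Bernoulli shifts over $G$ with finite alphabets are finitary factors of one another, with exponential tails for the coding radius. The construction also shows that the full $2$-shift over $G$ factors topologically onto every full shift.
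\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and statement of results}

A Bernoulli shift over a countable group $G$ is the shift action of $G$ on a product space $(\Sigma^{G},\kappa^{G})$. It is non-trivial if $\kappa$ is not a point mass. A basic question about these systems is when one of them can be coded from another, and how regular the code can be. For amenable groups there is an obstruction, since entropy does not increase under factor maps. Ornstein and Weiss \cite{OW} discovered that the obstruction disappears for the free group $F_{2}=\langle a,b\rangle$, where the rule
\[
x\mapsto(x_{g}+x_{ga},\;x_{g}+x_{gb})_{g\in F_{2}}\pmod 2
\]
turns one fair bit per site into two independent fair bits per site. This map is continuous, so it is a phenomenon of symbolic dynamics as well as of ergodic theory. Applied coset by coset, it works for every group containing $F_{2}$.

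For a general non-amenable group, the extensions of this example are of two kinds. Those of the first kind need a large source alphabet, whose size depends on the group. Ball \cite{Ball} proved that for some $n=n(G)$ the uniform Bernoulli shift on $n$ symbols factors onto $([0,1]^{G},\Leb^{G})$. Bartholdi \cite{Bar19} constructed, for some $n=n(G)$, an embedding of modules $\mathbb{F}_{2}[G]^{n+1}\rightarrow\mathbb{F}_{2}[G]^{n}$; its dual is a continuous, measure-preserving map from the $2^{n}$-shift onto the $2^{n+1}$-shift. Results of the second kind allow any source, but give only measurable maps. Here the definitive theorem is due to Bowen \cite{Bow11,Bow19}: over a non-amenable group, all non-trivial Bernoulli shifts factor onto one another. The proof passes through the Gaboriau--Lyons theorem \cite{GL} and infinite percolation clusters, and provides no continuity.\footnote{The word ``finitary'' in the title of \cite{Bow19} describes the interlacement process used there, and does not refer to the factor maps.}

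This leaves two problems. The first is whether Bowen's theorem holds in the finitary category. A factor map between shifts on countable alphabets is \emph{finitary} if, almost surely, each output symbol is determined by a finite part of the input. Finitary codes exist over $\mathbb{Z}$ whenever entropy decreases \cite{KS77}, even with exponential tails \cite{HHPR}; see \cite{MS} for the amenable setting. Bernoulli shifts with finite bases of equal entropy are finitarily isomorphic over $\mathbb{Z}$ \cite{KS79} and over every countably infinite group \cite{Sew22}. None of these results increases entropy. The second problem is the topological one: does the full $2$-shift factor onto the full $3$-shift over every non-amenable group? As far as we know, both problems have been open for groups without free subgroups.

We answer both affirmatively. The main result asks more than finitariness, namely continuity at every point. Write $\mu_{p}$ for the product measure on $\{0,1\}^{G}$ under which each coordinate equals $1$ with probability $p$.

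\begin{thm}\label{thm:main}
Let $G$ be a countable non-amenable group and $0<p<1$. Then there is a continuous equivariant map $\pi:\{0,1\}^{G}\rightarrow[0,1]^{G}$ which takes $\mu_{p}$ to $\Leb^{G}$.
\end{thm}

For general $p$ this appears to be new even when $G$ is free. The map can be made H\"older continuous, with any exponent. To state this, recall that $G$ is non-amenable if and only if there is a finite symmetric set $S\ni1_{G}$ such that
\begin{equation}\label{eq:doubling}
|ES|\geq2|E|\qquad\text{for every finite }E\subseteq G.
\end{equation}
(F\o lner's criterion gives this with some constant larger than $1$ in place of $2$, and one then passes to a power of $S$.) We fix such a set. We shall prove that for every $\lambda>0$ one can choose $\pi$, and a constant $C$, so that
\begin{equation}\label{eq:holder}
x|_{S^{n}}=x'|_{S^{n}}\quad\Longrightarrow\quad|\pi(x)_{1_{G}}-\pi(x')_{1_{G}}|\leq Ce^{-\lambda n}.
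\end{equation}

The \emph{coding radius} $R(x)$ of a factor map is the least $n$ such that $x|_{S^{n}}$ determines the output symbol at $1_{G}$.

\begin{cor}\label{cor:finitary}
Let $G$ be countable and non-amenable, and let $(\Sigma,\kappa)$ and $(\Sigma',\kappa')$ be countable probability spaces, with $\kappa$ not a point mass. Then there is a finitary factor map from $(\Sigma^{G},\kappa^{G})$ to $(\Sigma'^{G},\kappa'^{G})$. If $\Sigma'$ is finite and $\lambda>0$, the map can be chosen so that
\[
\kappa^{G}(R>n)=O(e^{-\lambda n}).
\]
In particular, it can be chosen so that the expected number of input symbols examined is finite.
\end{cor}

Since every standard probability space is a measurable image of $[0,1]$, Theorem \ref{thm:main} also contains Bowen's theorem. The proof uses no percolation, entropy theory or orbit equivalence.

\subsection{Application to symbolic dynamics}

The map $\pi$ is built from an intermediate map into a zero-dimensional shift, and we show that the intermediate map is onto. This solves the second problem.

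\begin{thm}\label{thm:top}
Let $G$ be countable and non-amenable. For every non-empty compact metrizable space $X$ there is a continuous equivariant surjection $\{0,1\}^{G}\rightarrow X^{G}$. In particular, all full shifts over $G$ on finite alphabets with at least two letters factor onto one another.
\end{thm}

Seward \cite[Theorem 1.2]{Sew14} proved that every action of a non-amenable group on a compact metrizable space is a factor of a subshift on $n(G)$ symbols. Bartholdi \cite{Bar10} proved that Moore's half of the Garden of Eden theorem fails over such a group, again for an alphabet depending on the group. In both results two letters now suffice.

\begin{cor}\label{cor:symbolic}
Let $G$ be countable and non-amenable.
\begin{enumerate}
\item[(a)] Every continuous action of $G$ on a compact metrizable space is a factor of a subshift of $\{0,1\}^{G}$.
\item[(b)] For every finite alphabet $\Sigma$ with $|\Sigma|\geq2$ there is a surjective cellular automaton on $\Sigma^{G}$ which identifies two configurations that differ at exactly one site.
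\end{enumerate}
\end{cor}

\subsection{Remark about the hypotheses and the target}

Theorems \ref{thm:main} and \ref{thm:top} fail for every amenable group, by monotonicity of entropy, so each of them characterizes non-amenability. Also, the target in Theorem \ref{thm:main} cannot be replaced by an arbitrary Bernoulli shift on a finite alphabet. A continuous map to such a shift is a block code, and so the probability of each output symbol lies in $\mathbb{Z}[p]$. Thus over no group can fair coins be coded continuously into fair three-sided dice, and the coding radius in Corollary \ref{cor:finitary} must in general be unbounded.

\subsection{Structure of the proof of Theorem \ref{thm:main}}

Our first step loosely resembles the method by which Hochman \cite{Hoc} showed that a Borel automorphism with no invariant probability measure has a two-set generator. He converts the failure of stationary statistics along an orbit into an \emph{allocation}: an injection $\mathbb{Z}\times\N\rightarrow\mathbb{Z}$ that gives every position its own supply of storage slots. Data is written in the slots, the allocation is made readable from a finite partition, and the alphabet is brought down to two symbols by using the room between widely spaced markers.

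A non-amenable group has no invariant mean, and this too produces allocations, whose slots are widely spaced and at bounded distance from their owners (Lemma \ref{lem:allocation}). The difficulty is that $\mu_{p}$ is invariant, so by mass transport no such allocation is an equivariant function of the input. We therefore attach to each slot a \emph{return address}, a small set of coordinates whose shape tells which site owns the slot. An output bit at $g$ is the parity of the number of nearby patterns of $1$s that are addressed to it. This rule is equivariant, because it listens to all possible slots. An allocation is chosen only in the analysis, where it shows that each site receives noise from many independent places. As a result every non-trivial Fourier coefficient of the output is very small (Section \ref{sec:code}). What makes two symbols enough is a comparison of exponents: addresses for a ball of radius $5r$ fit in a slot of size $2^{r/8}$, while sets expand by a factor $2^{r}$. In the language of computer science the rule is a small-bias generator \cite{NN}; polynomials of low degree were used to build such generators on finite sets in \cite{MST}.

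We next reserve one output bit per site as the input to a second code, and continue in this way, as one does when iterating the Ornstein--Weiss map. This gives infinitely many digits per site, which we assemble into a point of the circle. The cluster expansion \cite{KP} shows that the resulting field has positive $C^{1}$ densities with weak, exponentially decaying interactions (Section \ref{sec:iterate}). Theorem \ref{thm:top} is obtained at this stage.

The field is still not exactly independent. The remaining error is removed by an equivariant flow on $(\mathbb{R}/\mathbb{Z})^{G}$, constructed by Moser's method \cite{Mos}. As in \cite{KM}, the flow follows a Markov evolution that leads to the desired measure. This step does not use non-amenability, and we treat it first, in Section \ref{sec:strategy}.

\subsection{Further remarks}

Two natural questions are not settled here. We do not know whether every non-amenable group admits a \emph{block} code from one fair bit per site to two independent fair bits per site; there is no arithmetic obstruction in this case. We also do not know whether the failure of Myhill's half of the Garden of Eden theorem, proved in \cite{Bar19}, can always be witnessed on two letters.

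\section{Notation and conventions}\label{sec:notation}

We write $\N=\{1,2,\ldots\}$. The group acts on $\Sigma^{G}$ by $(gx)_{h}=x_{g^{-1}h}$. From now on $G$, $p$, $\lambda$ and a set $S$ as in \eqref{eq:doubling} are fixed, and $s=|S|$. Note that $|ES^{r}|\geq2^{r}|E|$ for all finite $E$.

We may assume that $S$ generates $G$. Indeed, let $G_{0}=\langle S\rangle$. A $G_{0}$-equivariant map $\pi_{0}$ on $\{0,1\}^{G_{0}}$ defines a $G$-equivariant map by $\pi(x)_{g}=\pi_{0}((x_{gh})_{h\in G_{0}})_{1_{G}}$. This map acts as a copy of $\pi_{0}$ on each left coset of $G_{0}$ separately, so it inherits all the properties we shall prove. We write $|g|$ for word length, and diameters refer to the left-invariant metric $|g^{-1}h|$.

For a binary array $x$ and a finite set $\alpha$ of its positions, let
\[
\chi_{\alpha}(x)=(-1)^{\sum_{j\in\alpha}x_{j}}.
\]
Expectation with respect to $\mu_{q}$ is denoted $\E_{q}$.

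Let $\T=\mathbb{R}/\mathbb{Z}$, with Haar measure $dz$ and distance $|z-z'|$. The metric
\[
D(z,z')=\sup_{g\in G}e^{-\lambda|g|}|z_{g}-z'_{g}|
\]
induces the product topology on $\T^{G}$. We consider real functions of finitely many coordinates of $z\in\T^{G}$, and possibly of a parameter $t\in[0,1]$. Such a function $f$ is \emph{regular} if it and its derivatives $\partial_{h}f=\partial f/\partial z_{h}$ are jointly continuous in all variables, and we then set
\[
\Vert f\Vert=\sup|f|+\sum_{h\in G}\sup|\partial_{h}f|.
\]
By the product rule, $\Vert ff'\Vert\leq\Vert f\Vert\Vert f'\Vert$ for any two regular functions $f,f'$.

Finally, we fix an integer $d\geq3$ and a number $0<\theta<1$ with
\begin{equation}\label{eq:d}
2^{(d-1)/8}>s^{5},\qquad\theta=1-2\min(p,1-p)^{d}.
\end{equation}

\section{Preliminary constructions}

This section constructs allocations and addresses. It then gives a way of turning digits into smoothly distributed points of $\T$, and states the form of the cluster expansion that we use.

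For each $r\in\N$ put
\[
\ell_{r}=\lfloor2^{r/8}\rfloor,\qquad K_{r}=\lfloor2^{r/2}\rfloor,\qquad I_{r}=\{0,1,\ldots,3r^{2}\},
\]
and choose $L_{r}\subseteq S^{r}$ with $|L_{r}|=\ell_{r}$. This is possible because $|S^{r}|\geq2^{r}$. The left translates of $L_{r}$ are called \emph{slots}.

\subsection{Allocations}

\begin{lem}\label{lem:allocation}
There is a map $F:G\times\{1,\ldots,K_{r}\}\rightarrow G$ such that $F(g,j)\in gS^{5r}$, and such that for $(g,j)\neq(g',j')$ no slot meets both $F(g,j)L_{r}$ and $F(g',j')L_{r}$.
\end{lem}

\begin{proof}
Write $L=L_{r}$ and $\Delta=LL^{-1}LL^{-1}$. This is a symmetric subset of $S^{4r}$ containing $1_{G}$, and $|\Delta|\leq2^{r/2}$. Let $M\subseteq G$ be maximal subject to the condition that $v^{-1}v'\notin\Delta$ for distinct $v,v'\in M$. If $wL$ meets both $vL$ and $v'L$, then $v^{-1}w$ and $w^{-1}v'$ lie in $LL^{-1}$, so $v^{-1}v'\in\Delta$. Hence it suffices to find an injection $F$ into $M$ with $F(g,j)\in gS^{5r}$.

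Let $E\subseteq G$ be finite. By maximality, for each $h\in ES^{r}$ the set $h\Delta\subseteq ES^{5r}$ contains a point of $M$. Each point of $M$ arises in this way from at most $|\Delta|$ elements $h$. Therefore
\[
|M\cap ES^{5r}|\geq\frac{|ES^{r}|}{|\Delta|}\geq K_{r}|E|.
\]
This is Hall's condition for the family of finite sets $M\cap gS^{5r}$, each repeated $K_{r}$ times. The marriage theorem provides $F$.
\end{proof}

\subsection{Addresses}

\begin{lem}\label{lem:addresses}
For all large $r$ there are $d$-element sets $A(u,i)\subseteq L_{r}$, indexed by $u\in S^{5r}$ and $i\in I_{r}$, such that the sets $vA(u,i)$ are distinct for distinct triples $(v,u,i)\in G\times S^{5r}\times I_{r}$.
\end{lem}

\begin{proof}
Write $\ell=\ell_{r}$. Call a $d$-element subset $A\subseteq L_{r}$ good if $hA\neq A$ for all $h\neq1_{G}$. We count the tuples $(a_{1},\ldots,a_{d})\in L_{r}\times\cdots\times L_{r}$ that do not enumerate a good set. At most $d^{2}\ell^{d-1}$ tuples have a repeated entry. Suppose that the entries are distinct and are permuted by some $h\neq1_{G}$. Then $ha_{1}=a_{i}$ with $i\neq1$. If $j$ is the least index outside $\{1,i\}$, then $ha_{j}=a_{k}$ with $k\neq j$, and so $a_{j}=a_{1}a_{i}^{-1}a_{k}$. Given $i$ and $k$, the entry $a_{j}$ is thus determined by the others. Hence there are at most $d^{2}\ell^{d-1}$ such tuples.

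It follows that for $\ell\geq4d^{2}$ there are at least $\ell^{d}/(2\cdot d!)$ good sets. Each has at most $\ell$ left translates inside $L_{r}$. So we can find at least $\ell^{d-1}/(2\cdot d!)$ good sets, none of which is a left translate of another. By \eqref{eq:d}, for large $r$ this number exceeds $s^{5r}(3r^{2}+1)\geq|S^{5r}\times I_{r}|$.
\end{proof}

\subsection{From digits to the circle}

Let $Y=\{0,1\}^{\N}$, with the uniform product measure $dy$. If a sequence is read as a binary expansion, the characters of $Y$ become discontinuous functions. We smooth them by reading three interleaved expansions and adding the results. Define $\sigma:Y\rightarrow\T$ by
\[
\sigma(y)=\sum_{j\geq1}2^{-j}(y_{3j-2}+y_{3j-1}+y_{3j})\pmod 1.
\]
If $y$ and $y'$ share their first $3m$ digits, then $|\sigma(y)-\sigma(y')|\leq3\cdot2^{-m}$.

\begin{lem}\label{lem:smooth}
The map $\sigma$ takes $dy$ to $dz$. For $\emptyset\neq J\subseteq\{1,\ldots,3m\}$ it takes the signed measure $\chi_{J}\,dy$ to $f_{J}\,dz$, where $f_{J}\in C^{1}(\T)$, $\int f_{J}\,dz=0$ and $\Vert f_{J}\Vert\leq16^{m}$.
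\end{lem}

\begin{proof}
Under $dy$ the three expansions are independent uniform points $t_{1},t_{2},t_{3}\in\T$, and $\sigma$ is their sum. This gives the first claim. Almost everywhere $\chi_{J}=w_{1}(t_{1})w_{2}(t_{2})w_{3}(t_{3})$, where each $w_{j}$ takes the values $\pm1$ and is constant on the dyadic intervals of length $2^{-m}$. So $f_{J}=w_{1}*w_{2}*w_{3}$. In particular $|f_{J}|\leq1$, and $\int f_{J}\,dz=\int\chi_{J}\,dy=0$.

Each $w_{j}$ has total variation at most $2^{m+1}$, so $|\widehat{w}_{j}(n)|\leq2^{m}/(\pi|n|)$ for $n\neq0$. Hence
\[
\sum_{n\neq0}2\pi|n|\,|\widehat{f}_{J}(n)|\leq\frac{2\cdot8^{m}}{\pi^{2}}\sum_{n\neq0}\frac{1}{n^{2}}<8^{m}.
\]
Thus $f_{J}$ is $C^{1}$, and $\Vert f_{J}\Vert\leq1+8^{m}\leq16^{m}$.
\end{proof}

\subsection{The cluster expansion}

Let $\mathcal{P}$ be a finite set with a symmetric and reflexive relation $\sim$. A subset of $\mathcal{P}$ is \emph{compatible} if no two distinct members of it are related. For $w:\mathcal{P}\rightarrow\mathbb{R}$ put
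\[
Z(w)=\sum_{\mathcal{Q}\subseteq\mathcal{P}\text{ compatible}}\ \prod_{\omega\in\mathcal{Q}}w(\omega),
\]
where the empty set contributes $1$. For a tuple $(\omega_{1},\ldots,\omega_{m})$, with repetitions allowed, put
\[
\varphi(\omega_{1},\ldots,\omega_{m})=\frac{1}{m!}\sum_{\mathcal{G}}(-1)^{\#\text{edges of }\mathcal{G}}.
\]
Here $\mathcal{G}$ ranges over the connected graphs on $\{1,\ldots,m\}$ in which every edge $ij$ satisfies $\omega_{i}\sim\omega_{j}$. The function $\varphi$ is symmetric, and it vanishes unless the tuple is connected under $\sim$.

\begin{thm}[Koteck\'y and Preiss \cite{KP}; for this form see {\cite[Proposition 5.3 and Theorem 5.4]{FV}}]\label{thm:KP}
Suppose that $W:\mathcal{P}\rightarrow[0,\infty)$ and $b:\mathcal{P}\rightarrow(0,\infty)$ satisfy
\begin{equation}\label{eq:KP}
\sum_{\omega'\sim\omega}W(\omega')e^{b(\omega')}\leq b(\omega)\qquad\text{for all }\omega\in\mathcal{P}.
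\end{equation}
Then for every $\omega_{1}\in\mathcal{P}$,
\begin{equation}\label{eq:KPbound}
\sum_{m\geq1}m\sum_{\omega_{2},\ldots,\omega_{m}}|\varphi(\omega_{1},\ldots,\omega_{m})|\prod_{j=2}^{m}W(\omega_{j})\leq e^{b(\omega_{1})}.
\end{equation}
Moreover, if $|w|\leq W$, then
\begin{equation}\label{eq:KPexp}
Z(w)=\exp\Big(\sum_{m\geq1}\ \sum_{\omega_{1},\ldots,\omega_{m}}\varphi(\omega_{1},\ldots,\omega_{m})\prod_{j=1}^{m}w(\omega_{j})\Big),
\end{equation}
and the series converges absolutely.
\end{thm}

If $\mathcal{P}$ is countable and satisfies \eqref{eq:KP}, then so do its finite subsets. By monotone convergence, \eqref{eq:KPbound} holds in this case too.

\section{General strategy}\label{sec:strategy}

In this section we give a condition under which a measure on $\T^{G}$ can be carried to Haar measure by a continuous equivariant map. The later sections construct a continuous image of $\mu_{p}$ that satisfies it.

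\subsection{Nearly uniform measures}

Let $\nu$ be a probability measure on $\T^{G}$ and $t\in[0,1]$. Sample a point from $\nu$ and then, independently at each site, keep the coordinate with probability $t$ and otherwise replace it by a fresh uniform point of $\T$. We call the resulting law the \emph{thinning} $\nu_{t}$. Thus $\nu_{1}=\nu$, and $\nu_{0}$ is Haar measure.

Let $P_{g}$ denote integration over the coordinate $z_{g}$. If the marginal of $\nu$ on a finite set $\Lambda\subseteq G$ has density $\rho$, then the marginal of $\nu_{t}$ has density
\begin{equation}\label{eq:thin}
\prod_{g\in\Lambda}\big(t+(1-t)P_{g}\big)\rho.
\end{equation}

\begin{defn}\label{def:near}
The measure $\nu$ is \emph{nearly uniform} if there are regular functions $U_{B}(t,z)$, indexed by the non-empty finite sets $B\subseteq G$, such that
\begin{enumerate}
\item[(a)] $U_{B}$ depends only on $t$ and $z|_{B}$, and $U_{gB}(t,gz)=U_{B}(t,z)$ for all $g\in G$;
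\item[(b)] $\sum_{B\ni1_{G}}e^{\lambda\diam B}\Vert U_{B}\Vert\leq1$;
\item[(c)] for every $t$ and every finite $\Lambda\subseteq G$, the marginal of $\nu_{t}$ on $\Lambda$ has density
\[
\rho_{\Lambda}(t,z)=\exp\Big(t\sum_{B\subseteq\Lambda}U_{B}(t,z)\Big).
\]
\end{enumerate}
\end{defn}

\subsection{From nearly uniform to uniform}

\begin{prop}\label{prop:transport}
If $\nu$ is nearly uniform, then there is an equivariant map $\Psi:\T^{G}\rightarrow\T^{G}$ which takes $\nu$ to Haar measure and satisfies
\[
D(\Psi z,\Psi z')\leq e^{21}D(z,z').
\]
\end{prop}

\begin{proof}
We construct a flow for each finite marginal and then pass to the limit.

\textbf{The flow on a finite set.} Fix a finite $\Lambda\subseteq G$. The continuous densities in (c) are marginals of a single measure, so $P_{g}\rho_{\Lambda}=\rho_{\Lambda\setminus\{g\}}$ for $g\in\Lambda$. By \eqref{eq:thin}, $\rho_{\Lambda}$ is a polynomial in $t$. Differentiating \eqref{eq:thin} and using the identity $t(1-P_{g})=(1-P_{g})(t+(1-t)P_{g})$, we get
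\begin{equation}\label{eq:dt}
t\,\partial_{t}\rho_{\Lambda}=\sum_{g\in\Lambda}(\rho_{\Lambda}-\rho_{\Lambda\setminus\{g\}}).
\end{equation}

For $g\in\Lambda$ put $H_{g}^{\Lambda}=\sum_{B:\,g\in B\subseteq\Lambda}U_{B}$. Then $|H_{g}^{\Lambda}|\leq1$ and $\rho_{\Lambda}=e^{tH_{g}^{\Lambda}}\rho_{\Lambda\setminus\{g\}}$. Let $\psi(t,H)=(e^{tH}-1)/t$, with $\psi(0,H)=H$, and write $z^{g,u}$ for $z$ with its $g$-th coordinate replaced by $u$. For $z_{g}\in[0,1]$ define
\begin{equation}\label{eq:field}
v_{g}^{\Lambda}(t,z)=-e^{-tH_{g}^{\Lambda}(t,z)}\int_{0}^{z_{g}}\psi\big(t,H_{g}^{\Lambda}(t,z^{g,u})\big)\,du.
\end{equation}
Since $P_{g}e^{tH_{g}^{\Lambda}}=1$, the integrand has mean zero in $u$ when $t>0$, and by continuity also when $t=0$. So $v_{g}^{\Lambda}$ is a well-defined regular function on $[0,1]\times\T^{\Lambda}$. As $\rho_{\Lambda\setminus\{g\}}$ does not depend on $z_{g}$, for $t>0$ we have
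\[
\partial_{g}(\rho_{\Lambda}v_{g}^{\Lambda})=-\rho_{\Lambda\setminus\{g\}}\,\psi(t,H_{g}^{\Lambda})=-\frac{\rho_{\Lambda}-\rho_{\Lambda\setminus\{g\}}}{t}.
\]
Together with \eqref{eq:dt} this gives the continuity equation
\[
\partial_{t}\rho_{\Lambda}+\sum_{g\in\Lambda}\partial_{g}(\rho_{\Lambda}v_{g}^{\Lambda})=0,
\]
which extends to $t=0$ by continuity. By Liouville's formula, the flow of $\dot{z}=v^{\Lambda}(t,z)$ on $\T^{\Lambda}$, run from time $1$ back to time $0$, takes the density $\rho_{\Lambda}(1,\cdot)$ to $\rho_{\Lambda}(0,\cdot)=1$.

Set $v_{g}^{\Lambda}=0$ for $g\notin\Lambda$, and let $\Psi_{\Lambda}$ be the resulting map of $\T^{G}$. We have shown that the marginal of $\Psi_{\Lambda}\nu$ on $\Lambda$ is Haar measure.

\textbf{Estimates.} Put $c(g,h)=\sum_{B\ni g}\sup|\partial_{h}U_{B}|$. Only sets containing $h$ contribute to this sum, so by (a) and (b),
\[
\sum_{h\in G}c(g,h)e^{\lambda|g^{-1}h|}\leq1.
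\]
For $|H|\leq1$ and $0\leq t\leq1$ we have $e^{\pm tH}\leq3$, $|\psi|\leq2$ and $|\partial\psi/\partial H|\leq3$. Thus \eqref{eq:field} gives
\[
|v_{g}^{\Lambda}|\leq6,\qquad|\partial_{g}v_{g}^{\Lambda}|\leq6c(g,g)+6,\qquad|\partial_{h}v_{g}^{\Lambda}|\leq15c(g,h)\quad(h\neq g).
\]
Since $|z_{h}-z'_{h}|\leq e^{\lambda|g|}e^{\lambda|g^{-1}h|}D(z,z')$, it follows that
\begin{equation}\label{eq:lip}
e^{-\lambda|g|}\,|v_{g}^{\Lambda}(t,z)-v_{g}^{\Lambda}(t,z')|\leq21\,D(z,z').
\end{equation}

\textbf{Passing to the limit.} Define $v_{g}$ by \eqref{eq:field}, with $H_{g}=\sum_{B\ni g}U_{B}$ in place of $H_{g}^{\Lambda}$. For each $g$ we have $H_{g}^{S^{n}}\rightarrow H_{g}$ uniformly, and hence $v_{g}^{S^{n}}\rightarrow v_{g}$ uniformly. So $v_{g}$ is continuous, is bounded by $6$, and satisfies \eqref{eq:lip}. Since balls in $G$ are finite,
\[
\varepsilon_{n}=\sup_{t,z,g}\,e^{-\lambda|g|}\,|v_{g}^{S^{n}}(t,z)-v_{g}(t,z)|\longrightarrow0.
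\]

Lift the fields $v$ and $v^{S^{n}}$ to the Banach space of those $z\in\mathbb{R}^{G}$ for which the norm $\sup_{g}e^{-\lambda|g|}|z_{g}|$ is finite. There they are bounded, continuous in $t$, $21$-Lipschitz in $z$, and periodic under integer vectors. By Picard's theorem $v$ has a unique flow. The flow from time $1$ to time $0$ descends to a map $\Psi$ of $\T^{G}$, and Gronwall's inequality gives
\[
D(\Psi z,\Psi z')\leq e^{21}D(z,z'),\qquad D(\Psi_{S^{n}}z,\Psi z)\leq e^{21}\varepsilon_{n}.
\]
By the second inequality $\Psi_{S^{n}}\nu\rightarrow\Psi\nu$ weakly, so every finite marginal of $\Psi\nu$ is Haar measure. Finally, (a) implies that $v_{gh}(t,gz)=v_{h}(t,z)$. The shifts are bounded operators on the Banach space, so they take solutions to solutions. By uniqueness, $\Psi$ is equivariant.
\end{proof}

\section{A coding theorem for one step}\label{sec:code}

Let $r$ be large enough for Lemma \ref{lem:addresses}, and fix addresses $A(u,i)$ as in that lemma. Define an equivariant map $\Phi_{r}:\{0,1\}^{G}\rightarrow\{0,1\}^{G\times I_{r}}$ by
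\begin{equation}\label{eq:code}
\Phi_{r}(x)_{g,i}=\sum_{u\in S^{5r}}\ \prod_{h\in guA(u,i)}x_{h}\pmod 2.
\end{equation}
The output at $g$ depends only on $x|_{gS^{6r}}$.

\begin{prop}\label{prop:bias}
Let $q\in\{p,\frac{1}{2}\}$. Let $\alpha\subseteq G$ and $\beta\subseteq G\times I_{r}$ be finite, and let $E$ be the projection of $\beta$ to $G$. Then
\[
\big|\E_{q}\big[\chi_{\alpha}\cdot(\chi_{\beta}\circ\Phi_{r})\big]\big|\leq\theta^{K_{r}|E|}.
\]
\end{prop}

\begin{proof}
We identify a multilinear monomial with its set of variables. The integrand is $(-1)^{Q(x)}$, where $Q$ is the polynomial over $\mathbb{F}_{2}$ obtained by adding the linear terms $x_{h}$, $h\in\alpha$, to the monomials $guA(u,i)$, for $(g,i)\in\beta$ and $u\in S^{5r}$. By Lemma \ref{lem:addresses}, the set $guA(u,i)$ determines $gu$, $u$ and $i$, and hence also $g$. So these monomials are distinct and none of them cancels. Each has degree $d$ and lies in a slot.

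Let $F$ be the allocation of Lemma \ref{lem:allocation}. For each $g\in E$ choose $i(g)$ with $(g,i(g))\in\beta$. For $1\leq j\leq K_{r}$ write $F(g,j)=gu$ with $u\in S^{5r}$, and put
\[
N_{g,j}=guA(u,i(g))\subseteq F(g,j)L_{r}.
\]
These are $K_{r}|E|$ pairwise disjoint monomials of $Q$, and no monomial of $Q$ meets two of them.

Condition on all coordinates outside $\bigcup N_{g,j}$. Then $Q$ becomes a constant plus a sum $\sum Q_{g,j}$, where $Q_{g,j}$ is a multilinear polynomial in the $d$ variables of $N_{g,j}$. The product of all $d$ variables has coefficient $1$ in $Q_{g,j}$, because the only monomial of $Q$ containing $N_{g,j}$ is $N_{g,j}$ itself. A multilinear polynomial over $\mathbb{F}_{2}$ is determined by the function it defines, so $Q_{g,j}$ takes both of the values $0$ and $1$. Each value has probability at least $\min(p,1-p)^{d}$, whence $|\E_{q}(-1)^{Q_{g,j}}|\leq\theta$.

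The variables $Q_{g,j}$ are conditionally independent. So the conditional expectation of $(-1)^{Q}$ is at most $\theta^{K_{r}|E|}$ in absolute value, and the claim follows by averaging.
\end{proof}

\section{Iterating the code, and putting it all together}\label{sec:iterate}

\subsection{The digits}

Let $r$ be a large integer, to be chosen in Section \ref{sub:choose}, and put
\[
r_{k}=r+k,\qquad m_{k}=\sum_{j=1}^{k}r_{j}^{2},\qquad R_{k}=6\sum_{j=1}^{k}r_{j}.
\]
Note that $m_{k}\leq r_{k}^{3}$. Given $x\in\{0,1\}^{G}$, set $\xi^{0}=x$, and for $k\geq1$ define
\[
\eta^{k}=\Phi_{r_{k}}(\xi^{k-1}),\qquad\xi_{g}^{k}=\eta_{g,0}^{k}.
\]
Thus bit number $0$ of each level is the input to the next level. We list the other bits $\eta_{g,i}^{k}$, $1\leq i\leq3r_{k}^{2}$, in lexicographic order of $(k,i)$, and obtain a sequence $y_{g}\in Y$. Finally, put $z_{g}=\sigma(y_{g})$. This defines equivariant maps
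\[
y:\{0,1\}^{G}\rightarrow Y^{G},\qquad z:\{0,1\}^{G}\rightarrow\T^{G}.
\]
The first $3m_{k}$ digits of $y_{g}$ come from levels $1,\ldots,k$ and depend only on $x|_{gS^{R_{k}}}$. In particular, both maps are continuous.

\begin{lem}\label{lem:modulus}
There is a constant $C_{0}$ such that $D(z(x),z(x'))\leq C_{0}e^{-\lambda n}$ whenever $x$ and $x'$ agree on $S^{n}$.
\end{lem}

\begin{proof}
Since $m_{k}$ grows cubically in $k$ and $R_{k}$ quadratically, the number $C_{0}=\sup_{k\geq0}3\cdot2^{-m_{k}}e^{\lambda R_{k+1}}$ is finite, and it is at least $1$. Let $|g|\leq n$, and choose $k\geq0$ with $R_{k}\leq n-|g|<R_{k+1}$. Then $x$ and $x'$ agree on $gS^{R_{k}}$, so
\[
|z(x)_{g}-z(x')_{g}|\leq3\cdot2^{-m_{k}}\leq C_{0}e^{-\lambda(n-|g|)}.
\]
The sites with $|g|>n$ contribute at most $e^{-\lambda n}$ to $D$.
\end{proof}

\subsection{Diagrams}

We now compute the Fourier coefficients of the law of $y$. A \emph{diagram} is a finite set $\omega$ of triples $(g,k,i)$ with $g\in G$, $k\in\N$ and $i\in I_{r_{k}}$. We associate to it the following objects.
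\begin{itemize}
\item Its layers are the sets $\omega_{k}=\{(g,i):(g,k,i)\in\omega\}$, and we put $\alpha_{k}=\{g:(g,0)\in\omega_{k}\}$. Its \emph{height} is the largest $k$ with $\omega_{k}\neq\emptyset$, or $0$ if $\omega=\emptyset$.
\item Its \emph{support} is $\supp\omega=\{(g,k):(g,k,i)\in\omega\text{ for some }i\}$.
\item Its \emph{output} is $\out\omega=\{(g,k,i)\in\omega:i\neq0\}$, which we regard as a set of digit positions of $y$. The projection of $\out\omega$ to $G$ is denoted $\col\omega$.
\item Its \emph{amplitude} is
\begin{equation}\label{eq:amp}
a(\omega)=\E_{p}\big[\chi_{\omega_{1}}\circ\Phi_{r_{1}}\big]\cdot\prod_{k\geq2}\E_{1/2}\big[\chi_{\alpha_{k-1}}\cdot(\chi_{\omega_{k}}\circ\Phi_{r_{k}})\big].
\end{equation}
\end{itemize}
All but finitely many factors in \eqref{eq:amp} equal $1$. The amplitude is unchanged when $\omega$ is translated on the left by an element of $G$.

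We make $G\times\N$ into a graph by declaring $(g,k)$ and $(h,j)$ \emph{adjacent} if
\[
g=h,\qquad\text{or}\qquad|k-j|\leq1\ \text{ and }\ |g^{-1}h|\leq12r_{\max(k,j)}.
\]
In particular every vertex is adjacent to itself. For diagrams we write $\omega\sim\omega'$ if some vertex of $\supp\omega$ is adjacent to some vertex of $\supp\omega'$.

\begin{lem}\label{lem:diagrams}
The amplitudes have the following properties.
\begin{enumerate}
\item[(a)] If $a(\omega)\neq0$, then $\omega$ and $\out\omega$ have the same height. Only finitely many diagrams with non-zero amplitude have a given output.
\item[(b)] For every finite set $\beta$ of digit positions, $\E_{p}[\chi_{\beta}\circ y]=\sum_{\omega:\,\out\omega=\beta}a(\omega)$.
\item[(c)] $|a(\omega)|\leq\prod_{(g,k)\in\supp\omega}\theta^{K_{r_{k}}}$.
\item[(d)] If $\omega\not\sim\omega'$, then $a(\omega\cup\omega')=a(\omega)a(\omega')$, and $\col\omega\cap\col\omega'=\emptyset$.
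\end{enumerate}
\end{lem}

\begin{proof}
Let $E_{k}$ be the projection of $\omega_{k}$ to $G$. The function $\chi_{\omega_{k}}\circ\Phi_{r_{k}}$ depends only on the coordinates in $E_{k}S^{6r_{k}}$. So if $a(\omega)\neq0$, then
\[
\alpha_{k-1}\subseteq E_{k}S^{6r_{k}}\qquad\text{for all }k\geq2.
\]
If $\omega$ has height $n\geq1$, this forces $\alpha_{n}=\emptyset$, and so $\out\omega$ also has height $n$. Descending from level $n$, the same inclusions leave only finitely many choices for each $\alpha_{k}$ once the output is given. This proves (a).

For (b), the case $\beta=\emptyset$ follows from (a). Otherwise let $\beta$ have layers $\beta_{1},\ldots,\beta_{n}$, so that $\chi_{\beta}(y)=\prod_{k\leq n}\chi_{\beta_{k}}(\eta^{k})$. The Fourier expansion of a function of finitely many bits is valid at every point. Hence for $k\geq2$ and any finite $\omega_{k}\subseteq G\times I_{r_{k}}$,
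\[
\chi_{\omega_{k}}(\eta^{k})=\sum_{\alpha}\E_{1/2}\big[\chi_{\alpha}\cdot(\chi_{\omega_{k}}\circ\Phi_{r_{k}})\big]\,\chi_{\alpha}(\xi^{k-1}),
\]
where $\alpha$ ranges over finite subsets of $G$ and only finitely many terms are non-zero. Moreover,
\[
\chi_{\alpha}(\xi^{k-1})\,\chi_{\beta_{k-1}}(\eta^{k-1})=\chi_{\omega_{k-1}}(\eta^{k-1}),\qquad\text{where }\omega_{k-1}=\beta_{k-1}\cup(\alpha\times\{0\}).
\]
Start with $\omega_{n}=\beta_{n}$, apply these two identities for $k=n,\ldots,2$, and then take the expectation over $x$. By (a), this accounts for every diagram with output $\beta$ and non-zero amplitude, and we obtain (b).

Part (c) follows by applying Proposition \ref{prop:bias} to each factor of \eqref{eq:amp}.

For (d), note that the $k$-th integrand in \eqref{eq:amp} depends only on the coordinates in $\alpha_{k-1}\cup E_{k}S^{6r_{k}}$, where $\alpha_{0}=\emptyset$. If $\omega\not\sim\omega'$, this set is disjoint from the corresponding set for $\omega'$. The $k$-th integrand for $\omega\cup\omega'$ is then a product of two independent variables, and its expectation factors. The last claim holds because vertices with the same $G$-coordinate are adjacent.
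\end{proof}

A \emph{polymer} is a non-empty diagram with connected support and non-zero amplitude. Let $\mathcal{P}$ be the set of polymers, with the relation $\sim$. By (a), every polymer has $\col\omega\neq\emptyset$. By (d), splitting the support into connected components is a bijection from the diagrams with non-zero amplitude to the finite compatible subsets of $\mathcal{P}$.

For finite $\Lambda\subseteq G$ and $n\in\N$, let $\mathcal{D}_{\Lambda,n}$ be the set of diagrams with non-zero amplitude, height at most $n$, and $\col\omega\subseteq\Lambda$. It is finite by (a). Under the bijection it corresponds to the compatible subsets of $\mathcal{P}_{\Lambda,n}=\mathcal{P}\cap\mathcal{D}_{\Lambda,n}$.

\subsection{Choosing the parameter $r$}\label{sub:choose}

For $\omega\in\mathcal{P}$ put
\[
b(\omega)=|\supp\omega|,\qquad W(\omega)=|a(\omega)|\prod_{(g,k)\in\supp\omega}16^{m_{k}}e^{12\lambda r_{k+1}}.
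\]
The two extra factors in $W$ will pay for derivatives and for distances, respectively.

\begin{lem}\label{lem:small}
If $r$ is large enough, then \eqref{eq:KP} holds, and
\begin{equation}\label{eq:root}
\sum_{\omega\in\mathcal{P}:\,1_{G}\in\col\omega}W(\omega)e^{b(\omega)}\leq1.
\end{equation}
\end{lem}

\begin{proof}
Set
\[
\delta_{k}=2^{3r_{k}^{2}+1}\,16^{m_{k}}\,e^{12\lambda r_{k+1}+1}\,\theta^{K_{r_{k}}},\qquad\tau=\sum_{k\geq1}s^{12r_{k+1}}\delta_{k},
\]
and write $\delta(v)=\delta_{k}$ for a vertex $v=(g,k)$. The $k$-th term of $\tau$ is at most $\exp(C_{1}r_{k}^{3}-c_{1}2^{r_{k}/2})$, where $C_{1},c_{1}>0$ depend only on $s$, $\lambda$ and $\theta$. Since $r_{k}=r+k$, it follows that $\tau\rightarrow0$ as $r\rightarrow\infty$. Choose $r$ so large that $\tau\leq1/e$ and Lemma \ref{lem:addresses} applies to every $r_{k}$.

Any vertex has at most $s^{12r_{k+1}}$ neighbors at level $k$. Hence for every vertex $v$,
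\begin{equation}\label{eq:nbr}
\sum_{u\text{ adjacent to }v}\delta(u)\leq\tau\leq1/e.
\end{equation}
A diagram with a given support is specified by a subset of $I_{r_{k}}$ at each vertex $(g,k)$ of the support. So by Lemma \ref{lem:diagrams}(c), for each finite $\gamma\subseteq G\times\N$,
\[
\sum_{\omega\in\mathcal{P}:\,\supp\omega=\gamma}W(\omega)e^{b(\omega)}\leq\prod_{u\in\gamma}\delta(u).
\]

Let $T_{N}(v)$ be the sum of the right-hand side over the connected sets $\gamma\ni v$ with at most $N$ vertices. We claim that $T_{N}(v)\leq e\delta(v)$. This is clear for $N=1$. If $v$ is removed from a connected set, then each remaining component contains a neighbor of $v$, and different components contain different neighbors. Therefore, by induction and \eqref{eq:nbr},
\[
T_{N+1}(v)\leq\delta(v)\prod_{u\text{ adjacent to }v}(1+T_{N}(u))\leq\delta(v)e^{e\tau}\leq e\delta(v).
\]
Letting $N\rightarrow\infty$, we obtain
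\[
\sum_{\omega\in\mathcal{P}:\,v\in\supp\omega}W(\omega)e^{b(\omega)}\leq e\delta(v).
\]
Summing this over the vertices $v$ adjacent to the support of a given polymer, and using \eqref{eq:nbr}, gives \eqref{eq:KP}. Summing it over $v\in\{1_{G}\}\times\N$ gives \eqref{eq:root}.
\end{proof}

From now on $r$ is fixed as in the lemma.

\subsection{The law of the output}

\begin{prop}\label{prop:onto}
The map $y:\{0,1\}^{G}\rightarrow Y^{G}$ is onto.
\end{prop}

\begin{proof}
Let $x$ have law $\mu_{p}$, and consider the first $3m_{n}$ digits of $y(x)_{g}$ for $g$ in a finite set $\Lambda$. By Fourier inversion and Lemma \ref{lem:diagrams}, the density of their joint law with respect to the uniform measure, evaluated at an array $y'$, is
\begin{equation}\label{eq:digitdensity}
\sum_{\omega\in\mathcal{D}_{\Lambda,n}}a(\omega)\chi_{\out\omega}(y').
\end{equation}
The summand is multiplicative over the components of $\omega$. So the sum equals $Z(w)$ for the weights $w(\omega)=a(\omega)\chi_{\out\omega}(y')$ on $\mathcal{P}_{\Lambda,n}$. These satisfy $|w|\leq W$, and by \eqref{eq:KPexp} the sum is positive. Thus the image of $y$ meets every cylinder of $Y^{G}$. The image is compact, so it is all of $Y^{G}$.
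\end{proof}

\begin{prop}\label{prop:near}
The image $\nu$ of $\mu_{p}$ under the map $z$ is nearly uniform.
\end{prop}

\begin{proof}
Let $\nu^{n}$ be the law of the point of $\T^{G}$ obtained from $y(x)$ by replacing all digits of levels greater than $n$ with independent fair bits, and then applying $\sigma$ at each site. The replacement moves each coordinate by at most $3\cdot2^{-m_{n}}$. So $\nu_{t}^{n}\rightarrow\nu_{t}$ weakly for every $t$.

For a diagram $\omega$ and $g\in\col\omega$, let $J(\omega,g)\subseteq\N$ be the non-empty set of positions in $y_{g}$ that belong to $\out\omega$. With the functions of Lemma \ref{lem:smooth}, put
\[
f_{\omega}(z)=\prod_{g\in\col\omega}f_{J(\omega,g)}(z_{g}).
\]
If $k$ is the highest level occurring in $J(\omega,g)$, then $(g,k)\in\supp\omega$ and $\Vert f_{J(\omega,g)}\Vert\leq16^{m_{k}}$. Hence
\begin{equation}\label{eq:fnorm}
\Vert f_{\omega}\Vert\leq\prod_{(g,k)\in\supp\omega}16^{m_{k}}.
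\end{equation}

After the replacement, the digits on $\Lambda$ have density \eqref{eq:digitdensity} on $Y^{\Lambda}$. By Lemma \ref{lem:smooth}, the marginal of $\nu^{n}$ on $\Lambda$ therefore has density $\sum_{\omega\in\mathcal{D}_{\Lambda,n}}a(\omega)f_{\omega}$. Each factor of $f_{\omega}$ has mean zero, so the operator in \eqref{eq:thin} multiplies $f_{\omega}$ by $t^{|\col\omega|}$. Thus the marginal of $\nu_{t}^{n}$ has density
\[
\sum_{\omega\in\mathcal{D}_{\Lambda,n}}t^{|\col\omega|}a(\omega)f_{\omega}(z).
\]
By Lemma \ref{lem:diagrams}(d), the summand is again multiplicative over components. So this density is $Z(w)$ for the weights $w(\omega)=t^{|\col\omega|}a(\omega)f_{\omega}(z)$ on $\mathcal{P}_{\Lambda,n}$, and $|w|\leq W$.

For a tuple $\Omega=(\omega_{1},\ldots,\omega_{m})$ of polymers, put $\col\Omega=\bigcup_{j}\col\omega_{j}$ and
\[
V_{\Omega}(t,z)=t^{\sum_{j}|\col\omega_{j}|-1}\,\varphi(\Omega)\prod_{j=1}^{m}a(\omega_{j})f_{\omega_{j}}(z).
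\]
The exponent of $t$ is non-negative, so $V_{\Omega}$ is regular. By \eqref{eq:KPexp}, the marginal of $\nu_{t}^{n}$ on $\Lambda$ has density
\begin{equation}\label{eq:expdensity}
\exp\Big(t\sum_{\Omega}V_{\Omega}(t,z)\Big),
\end{equation}
where $\Omega$ ranges over the tuples from $\mathcal{P}_{\Lambda,n}$.

If $\varphi(\Omega)\neq0$, then $\bigcup_{j}\supp\omega_{j}$ is connected, so any two of its vertices are joined by a simple path inside it. A step that leaves a vertex of level $k$ moves the $G$-coordinate by at most $12r_{k+1}$. Hence
\[
\diam\col\Omega\leq\sum_{j=1}^{m}\ \sum_{(g,k)\in\supp\omega_{j}}12r_{k+1}.
\]
With \eqref{eq:fnorm}, this gives $e^{\lambda\diam\col\Omega}\Vert V_{\Omega}\Vert\leq|\varphi(\Omega)|\prod_{j}W(\omega_{j})$. If $1_{G}\in\col\Omega$, then $1_{G}\in\col\omega_{j}$ for at least one of the $m$ indices $j$. Using the symmetry of $\varphi$, and then \eqref{eq:KPbound} and \eqref{eq:root}, we conclude that
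\begin{equation}\label{eq:total}
\sum_{\Omega:\,1_{G}\in\col\Omega}e^{\lambda\diam\col\Omega}\Vert V_{\Omega}\Vert\leq\sum_{\omega_{1}\in\mathcal{P}:\,1_{G}\in\col\omega_{1}}W(\omega_{1})e^{b(\omega_{1})}\leq1.
\end{equation}

Now define $U_{B}=\sum_{\Omega:\,\col\Omega=B}V_{\Omega}$, where $\Omega$ ranges over all tuples of polymers. Every object in this definition is equivariant under left translation. So by \eqref{eq:total} the series converges in norm, $U_{B}$ is regular, and conditions (a) and (b) of Definition \ref{def:near} hold. Also by \eqref{eq:total}, as $n\rightarrow\infty$ the densities \eqref{eq:expdensity} converge uniformly to $\exp(t\sum_{B\subseteq\Lambda}U_{B})$. Since $\nu_{t}^{n}\rightarrow\nu_{t}$, this proves (c).
\end{proof}

\subsection{Constructing the factor maps}

\begin{proof}[Proof of Theorem \ref{thm:main} and of \eqref{eq:holder}]
By Propositions \ref{prop:near} and \ref{prop:transport}, there is a continuous equivariant map $\Psi$ such that $\Psi\circ z$ takes $\mu_{p}$ to Haar measure on $\T^{G}$. The map $\T\rightarrow[0,1]$ that sends a point to twice its distance from $0$ is $2$-Lipschitz, and takes Haar measure to $\Leb$. Apply it to each coordinate of $\Psi(z(x))$, and call the result $\pi(x)$. Then $\pi$ is continuous and equivariant, and it takes $\mu_{p}$ to $\Leb^{G}$. By Lemma \ref{lem:modulus} and Proposition \ref{prop:transport}, it satisfies \eqref{eq:holder} with $C=2e^{21}C_{0}$.
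\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The space $X$ is a continuous image of the Cantor set $Y$. Apply a continuous surjection $Y\rightarrow X$ to each coordinate of $y(x)$, and use Proposition \ref{prop:onto}. For the last statement, note that a full shift on at least two letters factors onto $\{0,1\}^{G}$ by merging letters.
\end{proof}

\section{Proofs of Corollaries \ref{cor:finitary} and \ref{cor:symbolic}}

We first prove Corollary \ref{cor:finitary}. Choose a letter of $\Sigma$ whose probability $p$ lies strictly between $0$ and $1$. Recording its occurrences is a code of radius $0$ onto $(\{0,1\}^{G},\mu_{p})$, so we may take this shift as the source. Divide $[0,1]$ into consecutive intervals, one for each letter of $\Sigma'$, with lengths given by $\kappa'$. At each site $g$, output the letter whose interval contains $\pi(x)_{g}$. By Theorem \ref{thm:main} the output has law $\kappa'^{G}$.

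Almost surely $\pi(x)_{1_{G}}$ lies in the interior of one of the intervals, and then $R(x)<\infty$ by \eqref{eq:holder}. More precisely, if $R(x)>n$, then $\pi(x)_{1_{G}}$ lies within $Ce^{-\lambda n}$ of an endpoint. When $\Sigma'$ is finite, this has probability at most $2(|\Sigma'|+1)Ce^{-\lambda n}$. The number of input symbols examined is at most $s^{R}$, which has finite expectation once $\lambda>\log s$.

For Corollary \ref{cor:symbolic}(a), let $G$ act continuously on a non-empty compact metrizable space $X$. The map $w\mapsto(g^{-1}w)_{g\in G}$ identifies $X$ with a closed invariant subset of $X^{G}$. The preimage of this set under the map of Theorem \ref{thm:top} is a subshift of $\{0,1\}^{G}$ that factors onto $X$.

For Corollary \ref{cor:symbolic}(b), compose a surjection $\Sigma\rightarrow\{0,1\}$ applied at each site, the map $y$, and a continuous surjection $Y\rightarrow\Sigma$ applied at each site. The result is a continuous equivariant surjection of $\Sigma^{G}$, that is, a surjective cellular automaton. Take a constant configuration whose letter is sent to $0$, and change it at one site. The binary images of these two configurations contain at most one $1$. Every monomial in \eqref{eq:code} has degree $d\geq3$, so $\Phi_{r_{1}}$ sends both images to zero. Since $y(x)$ is a function of $\Phi_{r_{1}}(x)$, the automaton identifies the two configurations.

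\end{document}
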